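\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{remarks}{Remarks}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sy}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Compactness in H\"older norms and property $(P)$]{Compactness in H\"older norms: sufficiency and necessity of property $(P)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\mathbb{C}^{2}$. We show that the $\dbar$-Neumann operator of $\Omega$ is compact on a H\"older space if and only if the boundary satisfies Catlin's property $(P)$. More generally, in $\mathbb{C}^{n}$, compactness of $N_{n-1}$ on H\"older spaces is equivalent to property $(P_{n-1})$. There is a corresponding result for the Kohn Laplacian on compact pseudoconvex CR-submanifolds of hypersurface type. No symmetry, convexity, or finite type is assumed. As a consequence, $(P_{n-1})$ implies that $N_{n-1}$ is compact on $L^{p}$ for $1<p<\infty$. The situation in $L^{2}$ is different: there property $(P)$ is sufficient for compactness, but was recently found not to be necessary, even in $\mathbb{C}^{2}$.
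\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb{C}^{n}$ be a smooth bounded pseudoconvex domain, and let $N_{q}$ be its $\dbar$-Neumann operator on $(0,q)$--forms. The basic sufficient condition for compactness of $N_{q}$ on $L^{2}$ is property $(P_{q})$, introduced for $q=1$ by Catlin \cite{Catlin} and studied in depth by Sibony \cite{Sibony}. It asks for uniformly bounded functions with arbitrarily large complex Hessians on the boundary. The same conditions give compactness of the complex Green operator, on boundaries \cite{RS} and on CR-submanifolds of hypersurface type (see \cite{StraubeCR} and its references). Whether they are also necessary was for a long time a central question of the theory (\cite{FS01}, \cite{Straube}, Chapter 4). They are necessary for compactness of $N_{q}$ on convex domains \cite{FS98} and on smooth Hartogs domains in $\mathbb{C}^{2}$ \cite{CF}. In general they are not: counterexamples were recently given by Wang, Yuan, and Zhang in $\mathbb{C}^{3}$ \cite{WYZ}, and by Yuan in $\mathbb{C}^{2}$ \cite{Yuan}.

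Which estimate, then, does property $(P)$ characterize? We answer this question in $\mathbb{C}^{2}$, and for forms of degree $(n-1)$ in $\mathbb{C}^{n}$. \emph{For any $s>0$, the operator $N_{n-1}$ is compact on the H\"older space $\Lambda^{s}$ if and only if $b\Omega$ satisfies $(P_{n-1})$} (Theorem \ref{neumann}). In $\mathbb{C}^{2}$, the conjectured equivalence between compactness and property $(P)$ therefore holds on every smooth bounded pseudoconvex domain, once $L^{2}$ is replaced by $\Lambda^{s}$.

The result comes from one on CR-submanifolds. Biard and Straube \cite{BS} showed that $L^{2}$--compactness of the complex Green operator is best studied one microlocal cone at a time: it percolates up the complex on the positive cone and down on the negative cone. We work at the ends toward which these estimates percolate, that is, with forms of top degree on the positive cone, or equivalently with functions on the negative cone. There, the H\"older analogue of the microlocal compactness estimate in \cite{BS}, Lemma 1, turns out to be equivalent to a condition of type $(P)$. Both hold precisely when a complex tangential Brownian motion leaves the set of Levi flat points instantly (Theorem \ref{kohn}). This extends Sibony's criterion that a compact planar set has property $(P)$ if and only if its fine interior is empty.

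H\"older estimates for $N_{1}$ and for the Kohn Laplacian are classical on strictly pseudoconvex domains \cite{GS} and on domains of finite type in $\mathbb{C}^{2}$ \cite{FK, CNS}. At infinite type, estimates outside the $L^{2}$ scale have been obtained for special classes of domains by means of integral formulas, see for example \cite{HKR}. Neither subellipticity nor such formulas are available here. For sufficiency we use instead a maximum principle, applied to a Poisson extension of the solution. The idea of deriving sup norm estimates for $\dbar$ from a differential inequality for the modulus is due to Berndtsson \cite{Berndtsson}, in a one variable setting. For necessity, we follow Brownian paths that stay in the set of Levi flat points. Along these paths, the logarithm of the modulus of a holomorphic function is a submartingale. Applied to a function supplied by the Ohsawa--Takegoshi theorem, this shows that the paths spend a definite amount of time in very small sets, which is incompatible with compactness in H\"older norms. The analogy with magnetic Schr\"odinger operators that lies behind both arguments goes back to \cite{FS02, CF}.

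\section{Preliminaries and notation}\label{pre}

Throughout, $M$ is a smooth compact orientable pseudoconvex CR-submanifold of $\mathbb{C}^{n}$ of hypersurface type, without boundary, of CR-dimension $m-1\geq 1$. Thus there is a purely imaginary vector field $T$ on $M$, transverse to $T^{1,0}M\oplus T^{0,1}M$, such that
\[
[L,\overline{L}]=c(L)T \mod T^{1,0}M\oplus T^{0,1}M,\qquad c(L)\geq 0,
\]
for all sections $L$ of $T^{1,0}M$. We take the $\partial/\partial z_{j}$ to be orthonormal and denote by $L_{1},\dots,L_{n}$ their orthogonal projections onto $T^{1,0}M$. Summing a Hermitian form over the $L_{j}$ gives its trace on $T^{1,0}M$. Let $X_{1},\dots,X_{2n}$ be the real and imaginary parts of the $L_{j}$, and set
\[
\Delta_{H}=\sum_{i} X_{i}^{2},\qquad \lambda=\tfrac12\sum_{j} c(L_{j}),\qquad K=\{\lambda=0\}.
\]
So $K$ is the set where the Levi form vanishes identically. Modulo combinations of the $X_{i}$ with smooth coefficients,
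\begin{equation}\label{model}
-\sum_{j}\overline{L_{j}}L_{j}=-\Delta_{H}+\lambda T .
\end{equation}

Write $H_{h}$ for the complex Hessian of a real function $h$. Then $L_{j}\overline{L_{j}}h=H_{h}(L_{j})+W_{j}h$, where $W_{j}$ is the $(0,1)$ part of $[L_{j},\overline{L_{j}}]$. On $K$, $W_{j}\in T^{0,1}M$. Let $X_{0}$ be minus the real part of the orthogonal projection of $\sum W_{j}$ onto $T^{0,1}M$. It is a real combination of $X_{1},\dots,X_{2n}$, and the operator $\A=\Delta_{H}+X_{0}$ satisfies
\begin{equation}\label{trace}
\A h=\sum_{j}H_{h}(L_{j})\quad\text{on }K .
\end{equation}
The diffusion with generator $\A$ is the solution of $dx_{t}=\sqrt2\sum X_{i}(x_{t})\circ d\beta^{i}_{t}+X_{0}(x_{t})\,dt$, where the $\beta^{i}$ are independent Brownian motions; see \cite{Kunita} for the stochastic calculus used below. Let $\varsigma=\inf\{t>0: x_{t}\notin K\}$. We call $K$ \emph{thin} if $\varsigma=0$ almost surely for every starting point in $K$. If $K$ is not thin, Blumenthal's zero--one law gives a starting point for which $\varsigma>0$ almost surely.

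Recall that $M$ satisfies property $(P_{q})$ if for every $\kappa>0$ there is a $C^{2}$ function $h$ in a neighborhood of $M$, with $0\leq h\leq 1$, such that $H_{h}$ has trace at least $\kappa$ on every complex $q$-plane. Property $(P)$ means $(P_{1})$. The first part of the next lemma is essentially known, compare \cite{StraubeCR, Zhang}.

\begin{lemma}\label{potential}
$M$ satisfies $(P_{m-1})$ if and only if for every $\kappa>0$ there is $h\in C^{\infty}(M)$ with
\begin{equation}\label{barrier}
0\leq h\leq 1,\qquad \A h\geq\kappa\ \text{ on }K .
\end{equation}
This is the case if $K$ is thin.
\end{lemma}

\begin{proof}
If $(P_{m-1})$ holds, mollify the functions in the definition and use \eqref{trace}. Conversely, extend a function $h$ as in \eqref{barrier} to $\mathbb{C}^{n}$. The real field $iJT$ is nowhere tangent to $M$. So there is a real function $r$, vanishing on $M$, whose derivative along the $(0,1)$ part of $T$ is $-1$. From $L_{j}\overline{L_{j}}r=0$ we get $\sum H_{r}(L_{j})=2\lambda$. For $a$ large, $H_{h+ar}$ therefore has trace greater than $\kappa/2$ on $T^{1,0}M$ at all points of $M$. On $M$, the complex Hessian of $\operatorname{dist}(\cdot,M)^{2}$ is semidefinite, with kernel $T^{1,0}M$. For $a'$ large, the Hessian of $h+ar+a'\operatorname{dist}(\cdot,M)^{2}$ thus has trace greater than $\kappa/2$ on every $(m-1)$-plane. Near $M$ this function takes values in $[-1,2]$, and $(P_{m-1})$ follows.

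Now let $K$ be thin. For $a>0$, set
\[
q_{t}(x)=\mathbb{E}_{x}\exp\Big(-a\int_{0}^{t}\lambda(x_{r})\,dr\Big),\qquad v_{a}=\int_{0}^{1}q_{t}\,dt .
\]
These functions are smooth, because stochastic flows depend smoothly on the starting point, and $(\A-a\lambda)v_{a}=q_{1}-1$. For all starting points and all $t>0$ we have $\int_{0}^{t}\lambda(x_{r})\,dr>0$ almost surely. Hence $v_{a}$ decreases to $0$ as $a\to\infty$, uniformly by Dini's theorem. Choose $a$ so that $v_{a}\leq\eps$. Then also $q_{1}\leq\eps$, and $h=1-v_{a}/\eps$ satisfies \eqref{barrier} with $\kappa=(1-\eps)/\eps$.
\end{proof}

We denote by $\Psi^{k}$ the classical pseudodifferential operators of order $k$ on $M$, and by $\sigma(\cdot)$ the principal symbol. The common zero set of the $\sigma(X_{i})$ in $T^{*}M\setminus 0$ consists of two ray bundles $\Sigma^{\pm}$, with $\pm\sigma(T)>0$ on $\Sigma^{\pm}$. `Near $\Sigma^{\pm}$' will always mean microlocally in a conic neighborhood. We fix $\mathcal{P}^{\pm}\in\Psi^{0}$, equal to the identity near $\Sigma^{\pm}$ and smoothing near $\Sigma^{\mp}$; the usual microlocalizations (\cite{BS}, section 4) are of this kind. Set $D=(1+\sum X_{i}^{*}X_{i}+T^{*}T)^{1/2}\in\Psi^{1}$. If $f$ ranges over a bounded set of symbols of order $k$ on $[1,\infty)$, then $f(D)$ is bounded in $\Psi^{k}_{1,0}$ and has symbol $f(\sigma(D))$, up to an error bounded in $\Psi^{k-1}_{1,0}$ (\cite{Taylor}, Chapter XII).

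For real $s$, $\Lambda^{s}=B^{s}_{\infty,\infty}$ is the H\"older--Zygmund space; it is the usual H\"older space when $s>0$ is not an integer. Its norm is
\[
|w|_{s}=\|\phi_{0}(D)w\|_{\infty}+\sup_{\tau=2,4,\dots}\tau^{s}\|\phi(D/\tau)w\|_{\infty},
\]
where $\phi_{0},\phi$ generate a dyadic partition of unity. The norm of the $L^{2}$--Sobolev space $W^{s}$ is $\|w\|_{s}=\|D^{s}w\|$. Operators of order $k$ map $\Lambda^{s+k}$ to $\Lambda^{s}$. The dyadic decomposition gives, for $s'<s$, real $k$, and $j\geq1$,
\begin{gather}
|w|_{s'}\leq\eps|w|_{s}+C_{\eps}\|w\|_{k},\label{interp}\\
\|w\|_{\infty}^{2}\lesssim|w|_{-1}|w|_{1},\qquad \|w\|_{\infty}\lesssim j|w|_{0}+2^{-j}|w|_{1}.\label{sup}
\end{gather}

\section{Compactness estimates on CR-submanifolds}\label{cr}

The Kohn Laplacian and the boundary operator of the $\dbar$-Neumann problem differ by nonlocal terms, so we treat a class of operators that accommodates both. Call $P\in\Psi^{2}$ \emph{admissible} if $\sigma(P)>0$ off $\Sigma^{+}$ and
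\begin{equation}\label{admissible}
P=-\sum_{j}\overline{L_{j}}L_{j}+\sum_{i}B_{i}X_{i}+B_{0}+Q,
\end{equation}
where $B_{i},B_{0}\in\Psi^{0}$ and $Q\in\Psi^{2}$ is smoothing near $\Sigma^{+}$. Since $D^{s}X_{i}D^{-s}-X_{i}\in\Psi^{0}$, the operator $D^{s}PD^{-s}$ is admissible along with $P$. Also, $P$ is elliptic off $\Sigma^{+}$. Consequently, an operator in $\Psi^{k}$ that is smoothing near $\Sigma^{+}$ can be written, up to a smoothing error, as $FP$, with $F\in\Psi^{k-2}$ again smoothing near $\Sigma^{+}$.

\begin{lemma}\label{normal}
Let $P$ be admissible.

(i) Let $B\in\Psi^{0}$, and let $b\in C^{\infty}(M)$ be the restriction of $\sigma(B)$ to $\Sigma^{+}$. Then $B=b+\sum E_{i}X_{i}+E_{0}+FP$, with $E_{i},E_{0}\in\Psi^{-1}$ and $F\in\Psi^{-2}$ smoothing near $\Sigma^{+}$.

(ii) There are complex valued $b_{i}\in C^{\infty}(M)$ such that $\LL=-\A+\sum b_{i}X_{i}+\lambda D$ satisfies
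\begin{equation}\label{LP}
\LL=(I-F)P+\sum E_{ij}X_{i}X_{j}+E_{0},
\end{equation}
with $E_{ij}\in\Psi^{-1}$, $E_{0}\in\Psi^{0}$, and $F\in\Psi^{0}$ smoothing near $\Sigma^{+}$.
\end{lemma}

\begin{proof}
Near $\Sigma^{+}$, Taylor's formula expresses $\sigma(B)-b$ as a combination of the $\sigma(X_{i})$, with coefficients homogeneous of degree $-1$. What remains is of order $-1$, or smoothing near $\Sigma^{+}$. This gives (i). For (ii), insert \eqref{model} into \eqref{admissible} and apply (i) to the coefficients of the $X_{i}$. Then replace $T$ by $D$, using that near $\Sigma^{+}$,
\[
\sigma(D)-\sigma(T)=\frac{\sum|\sigma(X_{i})|^{2}}{\sigma(D)+\sigma(T)}.\qedhere
\]
\end{proof}

The next lemma controls the error terms in \eqref{LP}. It holds with no assumption on the type.

\begin{lemma}\label{second}
If $P$ is admissible, then $|X_{i}X_{j}w|_{-1}\lesssim|Pw|_{-1/2}+|w|_{0}$ for $w\in C^{\infty}(M)$.
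\end{lemma}

\begin{proof}
We first show that for real $r$,
\begin{equation}\label{LK}
|X_{i}w|_{r}\lesssim|\Delta_{H}w|_{r-1/2}+|w|_{r+1/2}.
\end{equation}
Given $p\in M$, take coordinates $(x,t)$ centered at $p$, from a bounded family, in which the complex tangent space at $p$ is $\{t=0\}$. Rescale by $x=\tau^{-1/2}x'$, $t=\tau^{-1}t'$, with $\tau$ large. The $\partial_{t}$-coefficient of $X_{i}$ vanishes at $p$. Hence the fields $\tau^{-1/2}X_{i}$ have coefficients bounded in $C^{\infty}$ on the unit ball of the new coordinates, and $\tau^{-1}\Delta_{H}+\partial_{t'}^{2}$ is uniformly elliptic there. The interior gradient estimate for this operator yields
\[
\|X_{i}v\|_{\infty}\lesssim\tau^{-1/2}\|\Delta_{H}v\|_{\infty}+\tau^{-3/2}\|v\|_{C^{2}}+\tau^{1/2}\|v\|_{\infty}.
\]
Take $v=\phi(D/\tau)w$. The commutators of $\phi(D/\tau)$ with $X_{i}$ and $\Delta_{H}$ are localized at frequency $\tau$ and have orders $0$ and $1$, respectively. Applied to $w$, they are bounded by constant multiples of $\tau^{-r-1/2}|w|_{r+1/2}$ and $\tau^{-r+1/2}|w|_{r+1/2}$. Multiplying by $\tau^{r}$ gives \eqref{LK}.

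By \eqref{model} and \eqref{admissible}, $\Delta_{H}=GP+V$ with $G\in\Psi^{0}$, $V\in\Psi^{1}$. So \eqref{LK} with $r=-1/2$ gives $|X_{i}w|_{-1/2}\lesssim|Pw|_{-1}+|w|_{0}$. Commuting $X_{j}$ with $\Delta_{H}$ and $V$, we find
\[
\Delta_{H}X_{j}w=X_{j}GPw+\sum V_{i}X_{i}w+V_{0}w,\qquad V_{i},V_{0}\in\Psi^{1}.
\]
Now apply \eqref{LK} to $X_{j}w$, with $r=-1$.
\end{proof}

For necessity we need test functions that are bounded in $\Lambda^{0}$, but dominate a large plurisubharmonic function. The use of the Ohsawa--Takegoshi theorem at a point just inside the boundary is familiar from proofs of noncompactness, see \cite{FS01}.

\begin{lemma}\label{test}
Let $p\in M$. There are a neighborhood $V$ of $p$ in $M$ and a constant $C_{1}$ with the following property. For all large $J$, there are a smooth plurisubharmonic function $g_{J}$, defined near $\overline{V}$ in $\mathbb{C}^{n}$, and a real function $\varphi_{J}\in C^{\infty}(M)$, such that
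\begin{gather*}
g_{J}(p)\geq J-C_{1},\qquad 0\leq g_{J}\leq C_{1}J\ \text{ and }\ \varphi_{J}\geq g_{J}-C_{1}\ \text{ on }\overline{V},\\
|\varphi_{J}|_{0}\leq C_{1},\qquad\|\varphi_{J}\|_{m+4}\leq e^{C_{1}J}.
\end{gather*}
\end{lemma}

\begin{proof}
The orthogonal projection onto $T_{p}M+JT_{p}M\cong\mathbb{C}^{m}$ is a CR-diffeomorphism of a neighborhood of $p$ onto a pseudoconvex hypersurface (see \cite{StraubeCR}), and it pulls back plurisubharmonic functions. We may thus assume that near $p=0$, $M$ is a hypersurface in $\mathbb{C}^{m}$. Let $\Omega'$ be the intersection of its pseudoconvex side with a small ball centered at $0$; this is a bounded pseudoconvex domain. Let $\mathbf{n}$ be the outward unit normal at $0$, and set $\eta=e^{-J}$.

If $\zeta\mathbf{n}\in\Omega'$, then $\re\zeta<|\zeta|/2$, whence $2|\zeta-\eta|^{2}\geq|\zeta|^{2}+\eta^{2}$. So the function $\eta(\zeta-\eta)^{-2}$ has bounded $L^{2}$ norm on $\Omega'\cap\mathbb{C}\mathbf{n}$. By \cite{OT}, it extends to a holomorphic function $f$ on $\Omega'$ with $\|f\|_{L^{2}(\Omega')}\lesssim1$. Set
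\[
G(z)=\eta\,|f(z-\eta\mathbf{n})|^{2},\qquad g_{J}=\log(1+G).
\]
For $z$ in a fixed small neighborhood $V_{1}$ of $0$ in $M$, the ball of radius $\eta/2$ about $z-\eta\mathbf{n}$ lies in $\Omega'$. The Cauchy estimates, the submean value inequality, and Fubini's theorem give
\[
G(0)=\frac{1}{16\eta},\qquad G+|\nabla G|\lesssim\eta^{-2m}\ \text{ on }V_{1},\qquad\int_{V_{1}}G\lesssim1 .
\]
The function $g_{J}$ is smooth and plurisubharmonic, and it has the stated bounds.

Identify $V_{1}$ with an open set in $\mathbb{R}^{2m-1}$, and let $u\geq1$ be the Hardy--Littlewood maximal function of $1+G\mathbf{1}_{V_{1}}$. By the theorem of Coifman and Rochberg \cite{CR}, the BMO norm of $\log u$ is bounded by a dimensional constant. By the weak type inequality, the means of $\log u$ over unit balls are bounded as well. So $\log u$ is bounded in $\mathrm{bmo}\subset\Lambda^{0}$. Let $\varphi_{J}$ be the mollification of $\log u$ at scale $\eta^{2m}$, with a nonnegative kernel, multiplied by a fixed $\chi\in C_{0}^{\infty}(V_{1})$ that equals $1$ on a neighborhood $V$ of $0$. The two norm bounds follow. Finally, $u\geq1+G$ on $V_{1}$, and $G$ varies by a bounded amount on balls of radius $\eta^{2m}$. Hence $\varphi_{J}\geq g_{J}-C_{1}$ on $\overline{V}$.
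\end{proof}

The following proposition is the heart of the paper.

\begin{proposition}\label{main}
Let $P$ be admissible and $s\in\mathbb{R}$. Then the following are equivalent:

(i) $M$ satisfies $(P_{m-1})$.

(ii) $K$ is thin.

(iii) For every $\eps>0$ there is $C_{\eps}$ such that
\begin{equation}\label{compest}
|w|_{s}\leq\eps|Pw|_{s}+C_{\eps}|w|_{s-1},\qquad w\in C^{\infty}(M).
\end{equation}
\end{proposition}

By \eqref{interp}, the last norm in \eqref{compest} may be replaced by any Sobolev norm. Before giving the proof, we draw the consequence for the Kohn Laplacian $\Box_{M}=\dbar_{M}^{*}\dbar_{M}$ on functions.

\begin{theorem}\label{kohn}
Let $M$ be a smooth compact orientable pseudoconvex CR-submanifold of $\mathbb{C}^{n}$ of hypersurface type, of CR-dimension $m-1\geq1$, and let $s\in\mathbb{R}$. Then $M$ satisfies $(P_{m-1})$ if and only if $K$ is thin, if and only if for every $\eps>0$ there is $C_{\eps}$ such that
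\begin{equation}\label{micro}
|\mathcal{P}^{-}u|_{s}\leq\eps|\Box_{M}u|_{s}+C_{\eps}|u|_{s-1},\qquad u\in C^{\infty}(M).
\end{equation}
\end{theorem}

\begin{proof}
Complex conjugation exchanges $\Sigma^{+}$ and $\Sigma^{-}$, and turns $\Box_{M}$ into a constant multiple of $P_{0}=\sum L_{j}^{*}L_{j}$. So \eqref{micro} amounts to
\begin{equation}\label{micro2}
|\mathcal{P}^{+}u|_{s}\leq\eps|P_{0}u|_{s}+C_{\eps}|u|_{s-1}.
\end{equation}
The operator $P=P_{0}+(\mathcal{P}^{-})^{*}D^{2}\mathcal{P}^{-}$ is admissible, and we check that \eqref{micro2} is equivalent to \eqref{compest}. The difference $P\mathcal{P}^{+}-\mathcal{P}^{+}P_{0}$ is smoothing near $\Sigma^{+}\cup\Sigma^{-}$, and $P_{0}$ is elliptic elsewhere. Hence $P\mathcal{P}^{+}=GP_{0}$ up to a smoothing operator, with $G\in\Psi^{0}$. So \eqref{compest} for $w=\mathcal{P}^{+}u$ gives \eqref{micro2}. Conversely, up to smoothing operators, $P_{0}=G'P$ and $I-\mathcal{P}^{+}=G''P$, with $G'\in\Psi^{0}$ and $G''\in\Psi^{-2}$. Since $|Pw|_{s-2}\leq\eps|Pw|_{s}+C_{\eps}|w|_{s-1}$, \eqref{micro2} gives \eqref{compest}.
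\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Replacing $P$ by $D^{s}PD^{-s}$, we may assume that $s=0$. Lemma \ref{potential} shows that (ii) implies (i). Let $\LL$, $b_{i}$, and $F$ be as in Lemma \ref{normal}(ii).

\medskip

\emph{(i) implies (iii).} Fix a smooth $w\neq0$, and put $\mu=|w|_{0}+|Pw|_{0}$. By Lemmas \ref{normal} and \ref{second},
\begin{equation}\label{mu}
|\LL w|_{0}+\sum|X_{i}X_{j}w|_{-1}\lesssim\mu .
\end{equation}
We study the function
\[
U(x,y)=(S_{y}w)(x),\qquad S_{y}=yDe^{-yD},\qquad 0<y\leq1 .
\]
It satisfies $DU=U/y-\partial_{y}U$. Also, $\phi(yD)$ is the product of $S_{y}$ with an operator that is uniformly bounded on $L^{\infty}$, so
\begin{equation}\label{normU}
|w|_{0}\lesssim\sup|U|+|w|_{-1}.
\end{equation}

Denote by $\Sy^{k}$ the class of families $E_{y}$, $0<y\leq 1$, such that for all $l\geq0$, $y^{-1}(y\partial_{y})^{l}E_{y}$ is bounded in $\Psi_{1,0}^{k+1}$ and $y(y\partial_{y})^{l}E_{y}$ is bounded in $\Psi_{1,0}^{k-1}$. Then $S_{y}\in\Sy^{0}$. Products and commutators with fixed operators obey the usual symbolic calculus, with remainders in these classes. By \eqref{sup},
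\begin{equation}\label{family}
\|E_{y}v\|_{\infty}\lesssim|v|_{k}\quad\text{uniformly in }y,\text{ if }E_{y}\in\Sy^{k}.
\end{equation}
By the chain rule, $[X_{i},S_{y}]=(y\partial_{y}S_{y})A_{i}$ modulo $\Sy^{-1}$. Here $A_{i}\in\Psi^{0}$ has as principal symbol the derivative of $\log\sigma(D)$ along the canonical lift of $X_{i}$ to $T^{*}M$. This symbol is real; let $\alpha_{i}$ be its restriction to $\Sigma^{+}$. Define real vector fields on $M\times(0,1]$ by $\widetilde{X}_{i}=X_{i}-\alpha_{i}y\partial_{y}$. Lemma \ref{normal}(i) gives
\[
\widetilde{X}_{i}S_{y}=S_{y}X_{i}+R_{i},\qquad R_{i}\in\sum_{j}\Sy^{-1}X_{j}+\Sy^{-1}+\Sy^{-2}P,
\]
and therefore $\widetilde{X}_{i}^{2}S_{y}=S_{y}X_{i}^{2}+R_{i}X_{i}+\widetilde{X}_{i}R_{i}$. Each of $R_{i}$, $R_{i}X_{i}$, and $\widetilde{X}_{i}R_{i}$ belongs to
\[
\sum_{j,k}\Sy^{-1}X_{j}X_{k}+\Sy^{0}+\Sy^{-1}P .
\]
Applied to $w$, each is $O(\mu)$ in sup norm, by \eqref{mu} and \eqref{family}. The same holds for $[S_{y},a]X_{i}$, when $a$ is a smooth function, and for $[S_{y},\lambda]D$, because these lie in $\Sy^{0}$. Let $\widetilde{\A}$ be the operator obtained from $\A$ by replacing each $X_{i}$, $i\geq1$, by $\widetilde{X}_{i}$. Applying $S_{y}$ to $\LL w$, we obtain
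\[
\Big|-\widetilde{\A}U+\sum b_{i}\widetilde{X}_{i}U+\lambda\Big(\frac{U}{y}-\partial_{y}U\Big)\Big|\lesssim\mu,\qquad |U|\lesssim\mu .
\]
Now $\widetilde{\A}|U|^{2}=2\re(\overline{U}\widetilde{\A}U)+2\sum|\widetilde{X}_{i}U|^{2}$, and the last sum absorbs the terms containing the $b_{i}$. Thus
\begin{equation}\label{kato}
(\widetilde{\A}+\lambda\partial_{y})|U|^{2}\geq\frac{2\lambda}{y}|U|^{2}-C_{0}\mu^{2},
\end{equation}
where $C_{0}$ does not depend on $w$.

Let $\eps>0$, and take $h$ as in \eqref{barrier}, with $\kappa=(C_{0}+1)/\eps$. Since $\lambda\geq0$, with equality only on $K$, there is $y_{0}\in(0,1)$, independent of $w$, such that
\[
\frac{2\eps\lambda}{y}+\eps\A h-C_{0}>0\quad\text{on }M\times(0,y_{0}].
\]
Consider $\Phi=|U|^{2}+\eps\mu^{2}h$. By \eqref{kato}, $(\widetilde{\A}+\lambda\partial_{y})\Phi>0$ at every point of $M\times(0,y_{0})$ where $|U|^{2}\geq\eps\mu^{2}$. Such a point cannot be a local maximum of $\Phi$. As $y\to0$, $U\to0$ uniformly. For $y\geq y_{0}$ we have $|U|\leq C_{\eps}|w|_{-1}$. It follows that
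\[
\sup|U|^{2}\leq2\eps\mu^{2}+C_{\eps}^{2}|w|_{-1}^{2}.
\]
Insert this into \eqref{normU}, and absorb the term $|w|_{0}$ contained in $\mu$. This proves (iii).

\medskip

\emph{(iii) implies (ii).} We first need to solve an equation. In local coordinates, the real part of the Weyl symbol of an admissible operator is bounded below. Indeed, near $\Sigma^{+}$ it equals
\[
\sum|\sigma(X_{i})|^{2}+\lambda\sigma(T)+O\Big(1+\sum|\sigma(X_{i})|\Big),
\]
and elsewhere the principal symbol is positive. The Fefferman--Phong inequality \cite{FP} and a quadratic partition of unity give $\re(Pv,v)\geq-C\|v\|^{2}$. Apply this to $D^{l}PD^{-l}$ for $l=-1$ and $l=m+4$. We get a constant $R\geq 1$ such that $\re((P+R)v,v)_{l}\geq\|v\|_{l}^{2}$ for both values of $l$. By the Hahn--Banach theorem, for each smooth $f$ there is $w\in W^{m+4}\subset C^{4}(M)$ with
\begin{equation}\label{solve}
(P+R)w=f,\qquad\|w\|_{m+4}\leq\|f\|_{m+4},\qquad\|w\|_{-1}\leq\|f\|_{-1}.
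\end{equation}
By density, \eqref{compest} and Lemma \ref{second} apply to such $w$.

Suppose that $K$ is not thin. Start the diffusion at a point $p\in K$ for which $\varsigma>0$ almost surely, and take $V$, $g_{J}$, $\varphi_{J}$ from Lemma \ref{test}. Choose $\Pi\in\Psi^{0}$, equal to the identity near $\Sigma^{+}$ and smoothing near $\Sigma^{-}$, such that $F\Pi$ is smoothing. By \eqref{sup}, $\|\Pi\varphi_{J}\|_{\infty}\leq C_{2}J$ for some $C_{2}\geq1$. Let $\theta_{t}$ be the complex martingale defined by
\[
d\theta_{t}=-2^{-1/2}\,\theta_{t}\sum b_{i}(x_{t})\,d\beta_{t}^{i},\qquad\theta_{0}=1 .
\]
Let $\zeta$ be the minimum of $\varsigma$, the exit time of $x_{t}$ from $V$, and the first time that $|\theta_{t}-1|=1/(8C_{2})$. Then $\zeta>0$ almost surely, so we can fix $t_{0}>0$ with $C_{1}\mathbb{P}(\zeta\leq t_{0})\leq1/2$. For continuous functions $v$, set
\[
\nu(v)=\frac{1}{t_{0}}\,\mathbb{E}\int_{0}^{t_{0}\wedge\zeta}v(x_{t})\,dt,\qquad
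\nu'(v)=\frac{1}{t_{0}}\,\mathbb{E}\int_{0}^{t_{0}\wedge\zeta}\theta_{t}\,v(x_{t})\,dt .
\]
Then $\nu$ is a positive measure of mass at most $1$, and $|\nu(v)-\nu'(v)|\leq\|v\|_{\infty}/(8C_{2})$. For $t<\zeta$ we have $\lambda(x_{t})=0$. By It\^o's formula, the drift of $\theta_{t}w(x_{t})$ is then $-\theta_{t}(\LL w)(x_{t})$. Consequently, for $w\in C^{2}(M)$,
\begin{equation}\label{ito}
|\nu'(\LL w)|\leq\frac{3}{t_{0}}\|w\|_{\infty},\qquad|\nu(\A w)|\leq\frac{2}{t_{0}}\|w\|_{\infty}.
\end{equation}

We estimate $\nu(\varphi_{J})$ in two ways. By \eqref{trace}, $g_{J}(x_{t\wedge\zeta})$ is a submartingale. So for $t\leq t_{0}$,
\[
\mathbb{E}\big[g_{J}(x_{t});\,t<\zeta\big]\geq g_{J}(p)-C_{1}J\,\mathbb{P}(\zeta\leq t_{0})\geq\frac{J}{2}-C_{1}.
\]
Averaging over $t$ gives
\begin{equation}\label{lower}
\nu(\varphi_{J})\geq\frac{J}{2}-2C_{1}.
\end{equation}
On the other hand, $\varphi_{J}$ is real, so $\varphi_{J}=2\re\Pi\varphi_{J}+\Pi^{0}\varphi_{J}$, where $\Pi^{0}\in\Psi^{0}$ is smoothing near $\Sigma^{+}\cup\Sigma^{-}$. Since $\A$ is elliptic elsewhere, $\Pi^{0}=\A G$ up to a smoothing operator, with $G\in\Psi^{-2}$. By \eqref{ito}, $\nu(\Pi^{0}\varphi_{J})$ stays bounded. Therefore
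\begin{equation}\label{upper}
\nu(\varphi_{J})\leq2|\nu'(\Pi\varphi_{J})|+\frac{J}{4}+O(1).
\end{equation}
We claim that $\nu'(\Pi\varphi_{J})=o(J)$ as $J\to\infty$. Then \eqref{upper} contradicts \eqref{lower}, and the proof is complete.

To prove the claim, let $0<\eps<1/(2R)$. Below, implied constants do not depend on $\eps$, $j$, or $J$. Remove the low frequencies by setting $f=\Pi(I-\phi_{0}(D/2^{j}))\varphi_{J}$. Then
\[
|f|_{0}\lesssim1,\qquad|f|_{-1/2}+\|f\|_{-1}+|Ff|_{0}\lesssim2^{-j/2},\qquad\|\Pi\varphi_{J}-f\|_{\infty}\leq C_{j}.
\]
Let $w$ be as in \eqref{solve}. By \eqref{compest},
\[
|w|_{0}\leq\eps|f|_{0}+\eps R|w|_{0}+C_{\eps}\|f\|_{-1}.
\]
Fix $j$, depending only on $\eps$, so that $(1+C_{\eps})2^{-j/2}\leq\eps$. Then $|w|_{0}\lesssim\eps$, and $|Pw|_{-1/2}=|f-Rw|_{-1/2}\lesssim\eps$. By \eqref{LP},
\[
e:=\LL w-f=-Ff-R(I-F)w+\sum E_{ik}X_{i}X_{k}w+E_{0}w .
\]
So Lemma \ref{second} gives $|e|_{0}\lesssim\eps$. Moreover, $|w|_{1}+|e|_{1}\lesssim\|\varphi_{J}\|_{m+4}\leq e^{C_{1}J}$. The second inequality in \eqref{sup} now yields $\|w\|_{\infty}+\|e\|_{\infty}\lesssim\eps J+1$. By \eqref{ito},
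\[
|\nu'(f)|\leq|\nu'(\LL w)|+|\nu'(e)|\lesssim\eps J+1 .
\]
Thus $\limsup_{J\to\infty}|\nu'(\Pi\varphi_{J})|/J\lesssim\eps$. As $\eps$ is arbitrary, the claim follows.
\end{proof}

\section{Compactness of the $\dbar$-Neumann operator}\label{domain}

Now let $M=b\Omega$, where $\Omega\subset\mathbb{C}^{n}$, $n\geq2$, is a smooth bounded pseudoconvex domain; thus $m=n$. We reduce the $\dbar$-Neumann problem to the boundary, following \cite{GS, CNS}. In degree $(n-1)$ the reduction can be done by an exact identity.

Subscripts on a defining function $\rho$ denote complex derivatives. Normalize $\rho$ so that $\sum|\rho_{j}|^{2}=1$ on $M$, and set $Z=\sum\rho_{\overline{j}}\,\partial/\partial z_{j}$. Then $Z+\overline{Z}$ is the outward unit normal, and we may take $T=Z-\overline{Z}$. Write a $(0,n-1)$--form as
\[
u=\sum_{j}(-1)^{j-1}u_{j}\,d\overline{z}_{1}\wedge\dots\wedge\widehat{d\overline{z}_{j}}\wedge\dots\wedge d\overline{z}_{n},
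\]
and identify it with $(u_{1},\dots,u_{n})$. Put $\dv u=\sum\partial u_{j}/\partial\overline{z}_{j}$ and $\partial\rho=(\rho_{1},\dots,\rho_{n})$. The complex Laplacian $\Box$ acts coefficientwise as a constant multiple of the ordinary Laplacian. For $u$ smooth on $\overline{\Omega}$, the two $\dbar$-Neumann boundary conditions read
\begin{equation}\label{bc}
u=a\,\partial\rho\ \text{ for some function }a,\qquad\dv u=0\qquad\text{on }M .
\end{equation}

Let $\HH$ denote harmonic extension, and $\mathcal{R}$ the solution operator of $\Box$ with zero boundary values. For $s>0$, $\HH$ maps $\Lambda^{s}(M)$ to $\Lambda^{s}(\overline{\Omega})$, and $\mathcal{R}$ maps $\Lambda^{s}(\overline{\Omega})$ to $\Lambda^{s+2}(\overline{\Omega})$. Also, $\|\HH a\|_{L^{2}(\Omega)}\approx\|a\|_{-1/2}$. For these facts, and their $L^{p}$ versions below, see for example \cite{Johnsen}. The Dirichlet-to-Neumann operator $\mathcal{N}$ is in $\Psi^{1}$, with principal symbol the Euclidean length $|\xi|$. Define
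\[
\Box^{+}a=\dv\HH(a\,\partial\rho)\big|_{M}.
\]

\begin{lemma}\label{reduction}
$\Box^{+}\in\Psi^{1}$, and there is an elliptic $E\in\Psi^{1}$ such that $P=E\Box^{+}$ is admissible.
\end{lemma}

\begin{proof}
Write $\partial_{j}=\partial/\partial z_{j}$ and $h_{j}=\HH(a\rho_{j})=\rho_{j}\HH a+\rho w_{j}$. Taking the normal derivative gives
\[
2w_{j}=[\mathcal{N},\rho_{j}]a-\big((Z+\overline{Z})\rho_{j}\big)a\quad\text{on }M .
\]
So $w_{j}|_{M}$ is obtained from $a$ by an operator in $\Psi^{0}$. Hence $\Box^{+}=\frac12(\mathcal{N}-T)$ modulo $\Psi^{0}$. The principal symbol of this operator is positive off $\Sigma^{+}$.

Let $\omega_{jk}=\partial_{j}h_{k}-\partial_{k}h_{j}$, and let $L_{jk}=\rho_{j}\partial_{k}-\rho_{k}\partial_{j}$; these fields are tangential. Because the $h_{j}$ are harmonic, $\partial_{j}\dv h=\sum_{k}\partial\omega_{jk}/\partial\overline{z}_{k}$. Multiplying by $\rho_{\overline{j}}$ and summing, we find
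\[
Z\dv h=\sum_{j<k}\overline{L_{jk}}\,\omega_{jk},\qquad\text{where }\ \omega_{jk}=-L_{jk}a+\rho_{j}w_{k}-\rho_{k}w_{j}\ \text{ on }M .
\]
The function $\dv h$ is harmonic as well, so $Z\dv h=\frac12(\mathcal{N}+T)\Box^{+}a$ on $M$. Therefore
\begin{equation}\label{factor}
\tfrac12(\mathcal{N}+T)\Box^{+}=-\sum_{j<k}\overline{L_{jk}}L_{jk}+\sum_{j<k}\overline{L_{jk}}B_{jk},\qquad B_{jk}\in\Psi^{0}.
\end{equation}
By Lagrange's identity, summing a Hermitian form over the $L_{jk}$, $j<k$, gives its trace on $T^{1,0}M$. Expanding in a local orthonormal frame then shows that $\sum_{j<k}\overline{L_{jk}}L_{jk}-\sum_{j}\overline{L_{j}}L_{j}$ is a combination of the $X_{i}$. So the right-hand side of \eqref{factor} has the form \eqref{admissible}. Take $E=\frac12(\mathcal{N}+T)+(\mathcal{P}^{-})^{*}D\mathcal{P}^{-}$. It has positive principal symbol and agrees with $\frac12(\mathcal{N}+T)$ near $\Sigma^{+}$.
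\end{proof}

\begin{theorem}\label{neumann}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\mathbb{C}^{n}$, $n\geq2$, and let $s>0$. Then $N_{n-1}$ maps $\Lambda^{s}_{(0,n-1)}(\overline{\Omega})$ compactly into itself if and only if $b\Omega$ satisfies property $(P_{n-1})$.
\end{theorem}

In particular, compactness on one H\"older space implies compactness on all of them. In $\mathbb{C}^{2}$, the degree covered by the theorem is the only one in which the problem is not elliptic.

\begin{corollary}\label{two}
On a smooth bounded pseudoconvex domain in $\mathbb{C}^{2}$, $N_{1}$ is compact on $\Lambda^{s}$, for some or for all $s>0$, if and only if the boundary satisfies property $(P)$. On the domain in $\mathbb{C}^{2}$ constructed in \cite{Yuan}, $N_{1}$ is compact on $L^{2}$, but on no H\"older space.
\end{corollary}

\begin{corollary}\label{Lp}
Let $\Omega$ be as in Theorem \ref{neumann}. If $b\Omega$ satisfies $(P_{n-1})$, then $N_{n-1}$ is compact on $L^{p}_{(0,n-1)}(\Omega)$ for $1<p<\infty$.
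\end{corollary}

\begin{proof}[Proof of Theorem \ref{neumann}]
Write $N=N_{n-1}$. By Lemma \ref{reduction},
\begin{equation}\label{compare}
|Pa|_{s}\lesssim|\Box^{+}a|_{s+1}\lesssim|Pa|_{s}+|a|_{s-1}.
\end{equation}

Assume $(P_{n-1})$. Then $N$ is compact on $L^{2}$, and so preserves smoothness up to the boundary (\cite{Catlin, KN}, \cite{Straube}, Chapter 4). For smooth $f$, \eqref{bc} gives
\begin{equation}\label{represent}
Nf=\mathcal{R}f+\HH(a\,\partial\rho),\qquad\Box^{+}a=-\dv\mathcal{R}f\big|_{M},
\end{equation}
with $a$ smooth. Here $|\Box^{+}a|_{s+1}\lesssim|\mathcal{R}f|_{s+2}\lesssim|f|_{s}$, and $\|a\|_{-1/2}\lesssim\|Nf-\mathcal{R}f\|_{L^{2}}\lesssim\|f\|_{L^{2}}$. Apply Proposition \ref{main} to $a$, and the analogue of \eqref{interp} on $\Omega$ to $\mathcal{R}f$. For every $\eps>0$, we obtain
\begin{equation}\label{final}
|Nf|_{s}\leq\eps|f|_{s}+C_{\eps}\|f\|_{L^{2}}.
\end{equation}
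Every $f\in\Lambda^{s}$ is the $L^{2}$--limit of smooth forms whose $\Lambda^{s}$ norms are at most a fixed multiple of $|f|_{s}$. Closed balls in $\Lambda^{s}$ are closed in $L^{2}$. So \eqref{final} extends to all $f\in\Lambda^{s}$. Since $\Lambda^{s}$ embeds compactly into $L^{2}$, $N$ is compact on $\Lambda^{s}$.

Conversely, assume that $N$ is compact on $\Lambda^{s}$. The standard argument by contradiction then gives $|Nf|_{s}\leq\eps|f|_{s}+C_{\eps}\|Nf\|_{L^{2}}$, and hence \eqref{final}. Let $a\in C^{\infty}(M)$, and set
\[
g=\Box^{+}a,\qquad u=\HH(a\,\partial\rho)-\rho\,(\HH g)\,\partial\rho,\qquad f=\Box u .
\]
The form $u$ satisfies \eqref{bc}, so $u=Nf$. Because $\HH g$ is harmonic, $f$ involves only derivatives of $\HH g$ of order at most one. Thus $|f|_{s}\lesssim|g|_{s+1}$, and for every $\eps'>0$,
\[
\|f\|_{L^{2}}\lesssim|g|_{1+s/2}\leq\eps'|g|_{s+1}+C_{\eps'}|a|_{s-1}.
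\]
Since $|a|_{s}\lesssim|u|_{s}$, \eqref{final} and \eqref{compare} now give \eqref{compest}. By Proposition \ref{main}, $b\Omega$ satisfies $(P_{n-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lp}]
Given $g\in C^{\infty}(M)$, apply \eqref{represent} to $f=-\Box(\rho\,(\HH g)\,\partial\rho)$. This produces a smooth solution $a=Sg$ of $\Box^{+}a=g$, with
\[
\|Sg\|_{-1/2}\lesssim\|f\|_{L^{2}}\lesssim\|g\|_{1/2}.
\]
The solution is unique, because $\Box^{+}a=0$ puts $\HH(a\,\partial\rho)$ in the kernel of $\Box$, which is trivial. Proposition \ref{main} with $s=0$, and approximation as above, show that $S$ is also bounded from $\Lambda^{1}$ to $\Lambda^{0}$. By interpolation of Besov spaces (\cite{BL}, Theorem 6.4.5), $S$ maps $B^{1-1/p}_{p,p}(M)$ to $B^{-1/p}_{p,p}(M)$ for $2\leq p<\infty$. Now $f\mapsto\dv\mathcal{R}f|_{M}$ is bounded from $L^{p}(\Omega)$ to $B^{1-1/p}_{p,p}(M)$, and $\HH$ is bounded from $B^{-1/p}_{p,p}(M)$ to $L^{p}(\Omega)$. By \eqref{represent}, $N$ is bounded on $L^{p}$ for $2\leq p<\infty$, and by self-adjointness for $1<p<\infty$. It is compact on $L^{2}$, hence on all these spaces, by Krasnosel'skii's interpolation theorem.
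\end{proof}

\begin{remarks}

\medskip

1) Theorem \ref{kohn} can equally be read in bidegree $(m,m-1)$, with $\mathcal{P}^{+}$ in place of $\mathcal{P}^{-}$, in accordance with the symmetry in \cite{BS}. The bundle of these forms is a trivial line bundle, and on it the Kohn Laplacian is a constant multiple of an operator of the form \eqref{admissible} with $Q=0$. Since the coefficients $B_{i}$ and $B_{0}$ are arbitrary, smooth weights in the inner products do not affect the theorem.

\medskip

2) We do not characterize compactness in $L^{2}$, and for $n\geq3$ we make no claim about $N_{q}$ when $q<n-1$. In those degrees, the function $\lambda$ in \eqref{model} is replaced by a matrix whose eigenvalues are half of a sum of $q$ Levi eigenvalues minus half the sum of the others. This matrix need not be semidefinite, so \eqref{kato} is lost. Du's recent example \cite{Du}, a domain of finite type in $\mathbb{C}^{3}$ without sup norm estimates for $\dbar$ on $(0,1)$--forms, suggests that the difficulty is not merely technical.

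\end{remarks}

\end{document}
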